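\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\w}{\omega}
\newcommand{\Tp}{$\mathbf{(T')}$}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Av}{Av}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Invariant measure and condition (T$'$) for RWDE]{Invariant measure viewed from the particle and condition (T$'$) for random walks in Dirichlet environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Perrel and Sabot proved that a recurrent random walk in Dirichlet environment on $\ZZ^2$ has no absolutely continuous invariant measure viewed from the particle, and that under Sznitman's condition \Tp{} it has an invariant probability when $\kappa>1$. We turn the first statement into an equivalence and remove condition \Tp{} from the second. In every dimension $d\ge2$, an absolutely continuous invariant measure exists if and only if the walk is transient. It is finite exactly when the Green function at the origin is integrable, and the velocity is then an explicit function of the mean Green function. On $\ZZ^2$ with non-zero drift, an invariant probability exists, and the walk is ballistic, if and only if $\kappa>1$. Finally, we prove that \Tp{} holds for all weights with non-zero drift, in every dimension $d\ge 2$. The main tool is a concentration estimate for the invariant measure along the drift, which comes from log-concavity.
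\end{abstract}

\maketitle

\section*{Introduction}

Kozlov's method \cite{Ko} studies a random walk in random environment through the environment seen from its position. It requires an invariant measure that is absolutely continuous with respect to the static law. Without reversibility such measures are hard to find. They have been constructed for balanced environments \cite{La}, for uniformly elliptic environments under ballisticity conditions \cite{BCR,Pe}, and for random walks in Dirichlet environment (RWDE) in dimension $d\ge3$ \cite{S13,Bo}.

For RWDE on $\ZZ^2$, Perrel and Sabot \cite{PS} obtained two conditional results. Let $d_\alpha$ be the drift of the weights and $\kappa$ the exponent of finite traps. If $d_\alpha=0$ and the walk is recurrent, there is no absolutely continuous invariant measure. If condition \Tp{} holds, there is an invariant probability when $\kappa>1$, and after a local acceleration for all $\kappa$. Condition \Tp{} was known when $\sum_i|\alpha_i-\alpha_{i+d}|>1$ \cite{T09} and when one weight is small enough \cite{BRS}. That it holds whenever $d_\alpha\neq0$ is conjectured in \cite{BRS,PS}.

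This paper contains three results. First, recurrence is the only obstruction to the existence of an invariant measure, and we compute the total mass of that measure and the velocity of the walk (Theorem~\ref{thA}). Second, the existence theorems of \cite{PS} hold for all $d_\alpha\ne0$ (Theorem~\ref{thB}). This proves Conjecture~1 of \cite{PS} for $d_\alpha\neq0$, and gives the characterization of planar ballisticity conjectured in \cite{ST17}. Third, condition \Tp{} holds whenever $d_\alpha\ne0$, in all dimensions $d\geq2$ (Theorem~\ref{thC}). We do not decide whether the planar walk with $d_\alpha=0$ is recurrent.

A recent preprint \cite{OA} proves that directional transience implies ballisticity for uniformly elliptic i.i.d.\ environments. Dirichlet environments are not uniformly elliptic, and for them this implication fails when $\kappa\le1$. Our argument does not use \cite{OA}.

In dimension $d\ge3$, Sabot \cite{S13} bounds the invariant measure by means of time reversal and of a flow of finite energy from the origin to infinity. The plane carries no such flow. We show that the part of a flow which follows the drift is much cheaper than its energy suggests: on a set $Q$, its cost is of order $|\partial Q|$ rather than $|Q|$. To see this we extend the change of variables of \cite[Section~3]{PS}, itself inspired by \cite{STa}, from two distinguished vertices to all of $\partial Q$. This produces a log-concave law in dimension $|\partial Q|-1$, to which the concentration of information content \cite{BM,FMW} applies. The resulting bounds yield the invariant probability. They also yield \Tp, through an exponentially weighted energy estimate in the spirit of \cite{Da} and the polynomial criterion of \cite{BDR,CR}.

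\section{Description of the model and known results}

\subsection{Dirichlet environment and time reversal}

Let $d\ge2$, let $e_1,\dots,e_d$ be the canonical basis, and put $e_{i+d}=-e_i$. A directed edge $e=(x,y)$ of $\ZZ^d$ has tail $\underline e=x$, head $\overline e=y$ and reversal $\check e=(y,x)$. Fix $\alpha_1,\dots,\alpha_{2d}>0$, give the edge $(x,x+e_i)$ the weight $\alpha_i$, and set
\[
\Sigma=\sum_{i=1}^{2d}\alpha_i,\qquad d_\alpha=\sum_{i=1}^{2d}\alpha_ie_i,\qquad \kappa=2\Sigma-\max_{i\le d}(\alpha_i+\alpha_{i+d}).
\]
Under $\PP$, let the $W_e$ be independent with laws $\Gamma(\alpha_e,1)$. The Dirichlet environment is $\w(x,y)=W_{xy}/\beta_x$, where $\beta_x=\sum_yW_{xy}$. It is independent of $\beta$. The quenched and annealed laws of the walk $X$ are $\sP^\w_x$ and $\sP_x$.

For a path $\sigma$, let $\w_\sigma$ be the product of its transition probabilities. For any positive weights,
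\begin{equation}\label{polya}
\EE[\w_\sigma]=\frac{\prod_e(\alpha_e)_{n_e}}{\prod_x(\alpha_x)_{n_x}},\qquad (a)_n=a(a+1)\cdots(a+n-1),
\end{equation}
where $n_e$ counts the traversals of $e$, $n_x$ counts the departures from $x$, and $\alpha_x$ is the total weight leaving $x$.

We write $B_r=[-r,r]^d\cap\ZZ^d$, and a \emph{box} is a translate of some $B_r$. For $Q\subset\ZZ^d$, $E(Q)$ is the set of edges with both ends in $Q$, $\partial Q$ is the set of vertices of $Q$ with a neighbour outside $Q$, and $Q^\circ=Q\setminus\partial Q$. The divergence is $\Div\theta(x)=\sum_{\underline e=x}\theta(e)-\sum_{\overline e=x}\theta(e)$.

For a finite set $\Lambda$, let $\psi=\psi_\Lambda$ be the solution of
\[
\psi=1\text{ outside }\Lambda,\qquad \beta_y\psi(y)=\sum_x\psi(x)W_{xy}\quad(y\in\Lambda).
\]
Put $\pi=\pi_\Lambda=\beta\psi$ and, for all edges,
\[
Z_{xy}=\psi(x)W_{xy},\qquad \check W_{yx}=Z_{xy}/\psi(y).
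\]
Define $\check\beta$ and $\check\w$ from $\check W$ as $\beta$ and $\w$ were defined from $W$. Then $\check\beta=\beta$ on $\Lambda$, and $Z_{xy}=\pi(x)\w(x,y)=\pi(y)\check\w(y,x)$ for $y\in\Lambda$.

\begin{lemma}[Time reversal, \cite{S11,ST11}]\label{rev}
The variables $\check W_e$ are independent, and $\check W_{\check e}$ has law $\Gamma(\alpha_e,1)$.
\end{lemma}

Indeed, identify $\Lambda^c$ to one vertex, subdividing parallel edges if necessary. The weights of this finite graph have zero divergence, so by \cite[Lemma~1]{ST17} the time reversal of its Dirichlet environment is a Dirichlet environment with the reversed weights. Multiplying by the total rates at the vertices, which are independent gamma variables, gives $\check W$. On edges with both ends outside $\Lambda$ we have $\check W_{\check e}=W_e$.

\subsection{Invariant measures}

Let $\tau_x$ denote translation by $x$. An \emph{invariant density} is a function $\rho:\Omega\to[0,\infty)$ of the environment, not a.s.\ zero, such that
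\begin{equation}\label{inv}
\rho(\w)=\sum_{i=1}^{2d}\w(-e_i,0)\,\rho(\tau_{-e_i}\w)\qquad\text{a.s.}
\end{equation}
This says that $\rho\cdot\PP$ is invariant for the chain $(\tau_{X_n}\w)$. If $\EE[\rho]=1$ we speak of an \emph{invariant probability}. In that case $\rho>0$ a.s., the stationary chain is ergodic, and there is no other invariant probability \cite[Theorem~1.2]{BS}.

Let $N$ be the number of visits to $0$, time $0$ included, and let $N_\Lambda$ be the number of those before the exit from $\Lambda$. Set
\[
G=\sE_0^\w[N],\qquad G_\Lambda=\sE_0^\w[N_\Lambda],\qquad G_R=G_{B_R}.
\]
The event $\{G<\infty\}$ is translation invariant. Hence the walk is either a.s.\ transient or a.s.\ recurrent.

\subsection{Known results}

\begin{theorem}\label{known}
\begin{enumerate}
\item[(a)] \cite{T09} For $R\ge1$, $\EE[G_R^p]<\infty$ if and only if $p<\kappa$. If $\kappa\le1$, then $X_n/n\to0$ a.s.
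\item[(b)] \cite{T15} If $\xi\in\RR^d$ and $\xi\cdot d_\alpha>0$, then $\xi\cdot X_n\to+\infty$ a.s.
\item[(c)] \cite{S11} If $d\ge3$, the walk is transient.
\item[(d)] \cite[Theorem~2.2]{PS} If $d=2$, $d_\alpha=0$ and the walk is recurrent, there is no invariant density.
\end{enumerate}
\end{theorem}

Condition \Tp{} in the direction of a unit vector $l$ \cite{Sz} requires that $l\cdot X_n\to+\infty$ a.s.\ and that, for each $a<1$, the variable $\sup_{n\le T_1}|X_n|^a$ has some finite exponential moment. Here $T_1$ is the first renewal time in direction $l$.

Let $O$ be a rotation with $Oe_1=l$. The polynomial condition $(P)_M$ in direction $l$ requires that, for some $L$ above an explicit constant and some $\tilde L\le70L^3$, the exit point $x$ from $O\big((-L,L)\times(-\tilde L,\tilde L)^{d-1}\big)$ satisfies $x\cdot l<L$ with annealed probability at most $L^{-M}$.

\begin{theorem}\label{CR}
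Consider a RWDE in dimension $d\ge2$ satisfying $(P)_M$ in direction $l$ for some $M\ge15d+5$. Then \Tp{} holds in direction $l$ \cite[Theorem~1.1]{CR}. If moreover $\kappa>2$, the annealed invariance principle holds, with non-degenerate covariance \cite[Theorem~3(a)]{BRS}.
\end{theorem}

\section{Main results}

\subsection{A concentration estimate along the drift}

For an edge $e$, set
\begin{equation}\label{grad}
\nabla_e=\log\psi(\underline e)-\log\psi(\overline e)=\log\check W_{\check e}-\log W_e .
\end{equation}
By Lemma~\ref{rev}, the sum of $\alpha_e\nabla_e$ over $E(Q)$ has variance $O(|Q|)$. The next lemma replaces the volume by the perimeter.

\begin{lemma}\label{key}
Let $Q$ and $\Lambda$ be finite sets with $Q^\circ\subset\Lambda$. There are a function $\Phi_Q$ of $(W_e)_{e\in E(Q)}$ and a function $\check\Phi_Q$ of $(\check W_e)_{e\in E(Q)}$ such that
\[
\sum_{e\in E(Q)}\alpha_e\nabla_e=\check\Phi_Q-\Phi_Q
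\]
and such that, for $|s|\le1/4$, both $\EE[e^{s\Phi_Q}]$ and $\EE[e^{s\check\Phi_Q}]$ are at most $\exp\big(2(\Sigma+1)s^2|\partial Q|\big)$.
\end{lemma}

\subsection{Invariant measure viewed from the particle}

\begin{theorem}\label{thA}
Let $d\ge2$, with arbitrary weights.
\begin{enumerate}
\item[(a)] An invariant density exists if and only if the walk is transient. In that case there is one, $\rho$, such that for every measurable $F\ge0$ on paths
\begin{equation}\label{sizebias}
\EE\big[\rho\,\sE_0^\w[F]\big]=\sE_0\big[(\Sigma-1+N)F\big].
\end{equation}
\item[(b)] An invariant probability exists if and only if $\EE[G]<\infty$. In that case, $\sP_0$-a.s.,
\[
\lim_{n\to\infty}\frac{X_n}{n}=\frac{d_\alpha}{\Sigma-1+\EE[G]}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thB}
Let $d=2$ and $d_\alpha\neq0$, and let $\rho$ be the density constructed in Theorem~\ref{thA}.
\begin{enumerate}
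\item[(a)] We have $\EE[\rho^p]<\infty$ for all $0<p<\kappa$. An invariant probability exists if and only if $\kappa>1$, and the velocity is non-zero if and only if $\kappa>1$.
\item[(b)] For each $q\ge1$ there is $R$ such that $\rho/G_R\in L^q(\PP)$. Thus, for every value of $\kappa$, the accelerated walk with jump rates $G_R(\tau_x\w)\w(x,y)$ has an invariant probability viewed from the particle, with density in $L^q(\PP)$.
\end{enumerate}
\end{theorem}

The corresponding statements for $d\ge3$ are due to Sabot \cite{S13} and Bouchet \cite{Bo}, who introduced local accelerations.

\subsection{Condition \Tp}

\begin{theorem}\label{thC}
Let $d\ge2$ and $d_\alpha\ne0$. In every direction $l$ with $l\cdot d_\alpha>0$, condition $(P)_M$ holds for all $M$, and so does condition \Tp.
\end{theorem}

Together with Theorem~\ref{CR}, this gives the following.

\begin{corollary}
If $d\ge2$, $d_\alpha\neq0$ and $\kappa>2$, the RWDE satisfies the annealed invariance principle with non-degenerate covariance.
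\end{corollary}

\subsection{What remains open}

Let $d=2$ and $d_\alpha=0$. By Theorem~\ref{thA}, the conclusion of Theorem~\ref{known}(d) is equivalent to its recurrence hypothesis, so that hypothesis cannot be weakened. The non-existence of an invariant \emph{probability}, conjectured in \cite{PS}, is equivalent to the a priori weaker statement $\EE[G]=\infty$. For $\kappa>1$ we prove neither of these.

\section{Proof of the concentration estimate}

Distinct connected components of $Q$ involve disjoint sets of edges, so we may treat them separately and add the resulting functions. Assume therefore that $Q$ is connected and has an edge. Write $I=Q^\circ$, $S=\partial Q$ and $m=\Div(\alpha\mathbf 1_{E(Q)})$. The function $m$ vanishes outside $S$ and has sum zero, and $\sum_{e\in E(Q)}\alpha_e\nabla_e=\langle m,\log\psi\rangle$.

\subsection{A log-concave conditional law}

Fix $o\in S$, and let $\mathcal T$ consist of one orientation of each edge of a spanning tree of $Q$. The weights on $E(Q)$ can be written uniquely as
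\[
W_{xy}=w_{xy}e^{U_y-U_x},\qquad U_o=0,\qquad w=1\text{ on }\mathcal T .
\]
The map $\log W\mapsto(\log w,U)$ is a linear bijection. Hence the density of $(\log w,U)$ is proportional to
\[
\exp\Big(\sum_{e\in E(Q)}\alpha_e\log w_e-\langle m,U\rangle-\sum_{x\in I}\beta_x-T\Big),
\qquad T=\sum_{e\in E(Q),\ \underline e\in S}W_e .
\]

Keeping $w$ and $U_S$ fixed, replace the variables $U_I$ by $\beta_I$, as in \cite[Lemma~3.3]{PS}. With $M=\operatorname{diag}(\beta_I)-w_{II}$, the definition of $\beta_I$ reads
\[
Me^{U_I}=w_{IS}e^{U_S}.
\]
The matrix $\operatorname{diag}(\beta_I)^{-1}w_{II}$ is conjugate to the transition matrix of the walk killed on $S$, so its spectral radius is less than one. Conversely, for any positive $\beta_I$ with this property, the vector $M^{-1}w_{IS}e^{U_S}$ has positive entries and determines $U_I$. So $U_I\mapsto\beta_I$ is a bijection onto a set which does not depend on $U_S$. Its differential is conjugate to $-M$, so its Jacobian $\det M$ does not depend on $U_S$ either. Moreover,
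\[
T=\sum_{i,j\in S}J_{ij}e^{U_j-U_i},\qquad J=w_{SS}+w_{SI}M^{-1}w_{IS},
\]
and $J$ has non-negative entries.

It follows that, given $(w,\beta_I)$, the vector $U_S$ has density proportional to $e^{-V}$ on $\{u\in\RR^S:u_o=0\}$, where
\[
V(u)=\langle m,u\rangle+\sum_{i,j\in S}J_{ij}e^{u_j-u_i}
\]
is convex. Let $\bar V=\int Ve^{-V}/\int e^{-V}$, a function of $(w,\beta_I)$, and define
\begin{equation}\label{Phi}
\Phi_Q=\bar V-\EE[T]-\langle m,U\rangle=(T-\EE[T])-(V(U_S)-\bar V).
\end{equation}

Define $\check\Phi_Q$ in the same way from $\check W$, the reversed weights and the reversed tree. Since $\check W_{yx}=W_{xy}\psi(x)/\psi(y)$, we have
\[
\check w_{yx}=w_{xy},\qquad \check U=\log\psi-\log\psi(o)-U,\qquad \check m=-m .
\]
Since $I\subset\Lambda$, we also have $\check\beta_I=\beta_I$. Therefore $\check J$ is the transpose of $J$, and $\check V(u)=V(-u)$. In particular $\bar V$ takes the same value for $W$ and for $\check W$. So does $\EE[T]=\sum_{E(Q)}\alpha_e-\Sigma|I|$. Hence
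\[
\check\Phi_Q-\Phi_Q=\langle m,\check U+U\rangle=\langle m,\log\psi\rangle .
\]

\subsection{Exponential moments}

We use the bound of \cite{FMW}, whose proof is short. Put $k=|S|-1$. The function $(p,v)\mapsto pV(v/p)$ is convex for $p>0$. By Pr\'ekopa's theorem,
\[
\varphi(p)=\log\int e^{-pV(v/p)}\,dv=k\log p+\log\int e^{-pV(u)}\,du
\]
is concave. Thus $\varphi(1-s)\le\varphi(1)-s\varphi'(1)$, with $\varphi'(1)=k-\bar V$. For $|s|\le1/2$ this gives
\[
\EE\big[e^{s(V(U_S)-\bar V)}\,\big|\,w,\beta_I\big]\le e^{k(-s-\log(1-s))}\le e^{ks^2}.
\]
The variable $T$ has a gamma law with parameter at most $\Sigma|S|$, so $\EE[e^{s(T-\EE[T])}]\le e^{\Sigma|S|s^2}$ for $|s|\le1/2$. The Cauchy--Schwarz inequality and \eqref{Phi} give the stated bound for $\Phi_Q$. By Lemma~\ref{rev}, the same argument applies to $\check\Phi_Q$. This proves Lemma~\ref{key}.\qed

\section{Proof of the existence of the invariant measure in the transient case}

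\subsection{An identity in finite volume}

Let $\Lambda\ni0$ be finite. Call a path an \emph{entrance path} if it starts outside $\Lambda$, stays in $\Lambda$ from its first step on, and ends at $0$. Then $\pi_\Lambda(0)=\sum_\sigma\beta_{\sigma_0}\w_\sigma$, the sum being over entrance paths. Hence
\[
\rho_\Lambda:=\EE[\pi_\Lambda(0)\mid\w]=\Sigma\sum_\sigma\w_\sigma .
\]

\begin{lemma}\label{finite}
The variable $H_\Lambda=\rho_\Lambda/G_\Lambda$ satisfies $\EE[H_\Lambda^2]\le\Sigma(\Sigma+1)$. If $\gamma$ is a path from $0$, stopped on leaving $\Lambda$, which visits $0$ exactly $k$ times, then
\[
\EE[\rho_\Lambda\w_\gamma]=(\Sigma-1+k)\,\EE[\w_\gamma].
\]
\end{lemma}

\begin{proof}
Cutting entrance paths at their first visit to $0$, we get
\[
\pi_\Lambda(0)/G_\Lambda\le\sum_x\psi_{\Lambda\setminus\{0\}}(x)W_{x0}.
\]
By Lemma~\ref{rev} applied to $\Lambda\setminus\{0\}$, the right-hand side has law $\Gamma(\Sigma,1)$. The first claim follows by Jensen's inequality.

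Let $a_x$ count the arrivals of a path at $x$. The concatenation of an entrance path $\sigma$ with $\gamma$ has as many arrivals as departures at each $x\in\Lambda$, and exactly one departure from outside $\Lambda$. By \eqref{polya},
\[
\Sigma\,\EE[\w_\sigma\w_\gamma]=
\frac{\prod_e(\alpha_e)_{n_e(\gamma)}}{\prod_{x\in\Lambda}(\Sigma)_{a_x(\gamma)}}\cdot
\frac{\prod_e(\alpha_e+n_e(\gamma))_{n_e(\sigma)}}{\prod_{x\in\Lambda}(\Sigma+a_x(\gamma))_{a_x(\sigma)}} .
\]
Consider the RWDE started at $0$ in which $\check e$ has weight $\alpha_e+n_e(\gamma)$. By \eqref{polya} again, the second factor is the annealed probability that this walk follows the reversal of $\sigma$. This walk leaves $\Lambda$ a.s., so the second factors sum to one over $\sigma$. For $x\in\Lambda$ we have $a_x(\gamma)=n_x(\gamma)$, except that $a_0(\gamma)=k-1=n_0(\gamma)-1$. Hence the first factor equals $(\Sigma-1+k)\EE[\w_\gamma]$.
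\end{proof}

\subsection{Proof of Theorem~\ref{thA}(a)}

If the walk is recurrent, then $d=2$ and $d_\alpha=0$ by Theorem~\ref{known}(b),(c). There is then no invariant density, by Theorem~\ref{known}(d).

Assume that the walk is transient. Let $\Av_n$ denote the average over the boxes $\Lambda=z+B_{2n}$ with $z\in B_n$. All of them contain $B_n$. Along a subsequence, $\Av_nH_\Lambda$ converges weakly in $L^2(\PP)$ to some $H\ge0$. Set $\rho=GH$.

Suppose that $F_\Lambda$ and $F$ are functions of $\w$, that $|G_\Lambda F_\Lambda|$ is bounded by a constant, and that $\sup_{\Lambda\supset B_n}|F_\Lambda-F|\to0$ a.s. Then $\sup_{\Lambda\supset B_n}|G_\Lambda F_\Lambda-GF|\to0$ in $L^2$. Since the $H_\Lambda$ are bounded in $L^2$, along the subsequence
\begin{equation}\label{lim}
\Av_n\EE[\rho_\Lambda F_\Lambda]\longrightarrow\EE[\rho F].
\end{equation}

When $\Lambda\supset B_1$, the equation for $\pi_\Lambda$ at $0$ gives
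\[
\rho_\Lambda(\w)=\sum_i\w(-e_i,0)\rho_{\Lambda+e_i}(\tau_{-e_i}\w).
\]
Multiply by a bounded function which vanishes unless $G(\tau_x\w)\le t$ for all $x\in B_1$, take expectations, and apply $\Av_n$. Shifting the family of boxes by $e_i$ changes only a proportion $O(1/n)$ of them. By translation invariance of $\PP$ and \eqref{lim}, and since $t$ is arbitrary, $\rho$ satisfies \eqref{inv}.

Next, let $A$ be an event depending on finitely many steps, and take $F_\Lambda=\sP_0^\w(A,\,N_\Lambda=k)$. The variable $N_\Lambda$ is geometric with mean $G_\Lambda$, so $G_\Lambda F_\Lambda\le1$. Lemma~\ref{finite} and \eqref{lim} give
\[
\EE\big[\rho\,\sP_0^\w(A,\,N=k)\big]=(\Sigma-1+k)\,\sP_0(A,\,N=k).
\]
This proves \eqref{sizebias}. In particular $\EE[\rho]=\Sigma-1+\EE[G]>0$.\qed

\subsection{Proof of Theorem~\ref{thA}(b)}

If $\EE[G]<\infty$, we normalize $\rho$. Conversely, let $\rho'$ be an invariant probability. By (a) the walk is transient, so $\rho$ is defined. For each $t$, the function $\min(\rho/\rho',t)$ is bounded and superharmonic for the time reversal of the stationary chain with law $\rho'\cdot\PP$. It is therefore harmonic, and constant by ergodicity. So $\rho$ is a multiple of $\rho'$, and $\EE[G]<\infty$.

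In this case the ergodic theorem gives $X_n/n\to\EE[\rho\,\sE_0^\w[X_1]]/\EE[\rho]$ a.s. By \eqref{sizebias}, the numerator equals
\[
\Sigma\,\sE_0[X_1]+\sum_{n\ge1}\sE_0[X_1;\,X_n=0],
\]
where the series converges absolutely and the first term is $d_\alpha$. A cyclic permutation of the increments of a closed path does not change its annealed probability. Hence $\sE_0[X_1;X_n=0]=\frac1n\sE_0[X_n;X_n=0]=0$.\qed

\section{Proof of the integrability of the invariant measure}

In this section and the next, $d\ge2$ and $d_\alpha\ne0$.

\subsection{A flow which follows the drift}

\begin{lemma}\label{flow}
There are a real function $\theta$ on the edges, sets $Q_j\subset B_{Cj}$ with $|\partial Q_j|\le Cj$, and numbers $0\le c_j\le Cj^{-5/3}$, for $j\ge1$, such that
\[
\Div\Big(\theta+\sum_{j\ge1}c_j\,\alpha\mathbf 1_{E(Q_j)}\Big)=\delta_0,
\qquad
\sum_{e\notin E(B_r)}\theta(e)^2\le Cr^{-1/3}\quad(r\ge1).
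\]
If $d\ge3$, the $Q_j$ can be taken empty.
\end{lemma}

\begin{proof}
For $d\ge3$, take the unit electric current from $0$ to infinity, which is $O(|x|^{1-d})$ at $x$.

Let $d=2$ and write $d_\alpha=(b_1,b_2)$. By symmetry we may assume $b_1>0$. Put $t=b_2/b_1$ and $h_n=n^{2/3}$. For $n\ge1$, let $F_n$ be the distribution function of the uniform law on $I_n=[tn-h_n,tn+h_n]$, and let $F_0=\mathbf 1_{[0,\infty)}$. Define $\theta^*$ by
\begin{align*}
\theta^*\big((n,y),(n+1,y)\big)&=F_n(y)-F_n(y-1)&&(n\ge0),\\
\theta^*\big((n,y),(n,y+1)\big)&=F_{n-1}(y)-F_n(y)&&(n\ge1),
\end{align*}
and $\theta^*=0$ on all other edges. Then $\Div\theta^*=\delta_0$. Set
\[
Q_j=\{(n,y)\in\ZZ^2:1\le n\le j,\ y\in I_n\},\qquad c_j=\frac1{2b_1}\Big(\frac1{h_j}-\frac1{h_{j+1}}\Big).
\]
The endpoints of $I_n$ move by $O(1)$ from one column to the next, so $|\partial Q_j|\le Cj$. Let $\theta$ be supported on the edges of direction $e_1$ or $e_2$, and equal there to $\theta^*$ minus the net flow of $\sum_jc_j\alpha\mathbf 1_{E(Q_j)}$. The divergence condition then holds.

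Consider the edges issued from column $n$. At points of $I_n$ further than a constant from its endpoints, the net flow is $1/(2h_{n+1})$ horizontally and $t/(2h_n)$ vertically. At the same points, $\theta^*$ equals $1/(2h_n)$ horizontally and $t/(2h_n)+O(1/n)$ vertically. So $\theta=O(1/n)$ on these $O(h_n)$ edges. On $O(1)$ further edges $\theta=O(1/h_n)$, and elsewhere $\theta=0$. Column $n$ therefore contributes $O(n^{-4/3})$ to $\sum\theta^2$.
\end{proof}

\subsection{Local approximation of $\log\psi$}

\begin{proposition}\label{local}
For each $p\ge1$ there are $\varepsilon>0$ and $C<\infty$, depending only on $p$ and the weights, with the following property. For every box $\Lambda$ and every $D\in[1,\infty]$ there are variables $A_x$ and $\check A_x$, $x\in\ZZ^d$, which are functions of $W$ and of $\check W$ respectively on $E(x+B_D)$, such that:
\begin{enumerate}
\item[(i)] $\EE[e^{\langle\nu,A\rangle}]\le C$ and $\EE[e^{\langle\nu,\check A\rangle}]\le C$ for every finitely supported real function $\nu$ with $\|\nu\|_1\le p$ and $\|\nu\|_2\le\varepsilon$;
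\item[(ii)] $\PP\big(|\log\psi(x)-A_x-\check A_x|>1\big)\le Ce^{-D^{1/6}/C}$, and $\log\psi=A+\check A$ if $D=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j_0$ be a large integer, depending on $p$. In Lemma~\ref{flow}, move the terms $j<j_0$ into $\theta$. This changes only the constant in the bound on $\theta$.

Put $\bar\Lambda=\Lambda+B_1$ and $Q_{x,j}=(x+Q_j)\cap\bar\Lambda$. Then $Q_{x,j}^\circ\subset\Lambda$. Also $|\partial Q_{x,j}|\le Cj$, since these sets are empty unless $d=2$. The function $\log\psi$ has finite support, and $\nabla_e=0$ outside $E(\bar\Lambda)$. Summation by parts gives
\[
\log\psi(x)=\sum_{e\in E(\bar\Lambda)}\theta(e-x)\nabla_e+\sum_{j\ge j_0}c_j\sum_{e\in E(Q_{x,j})}\alpha_e\nabla_e .
\]
Let $g_e=\log W_e-\EE[\log W_e]$. By \eqref{grad} and Lemmas~\ref{rev} and~\ref{key}, $\log\psi(x)$ is the sum of
\[
A^\infty_x=-\sum_{e\in E(\bar\Lambda)}\theta(e-x)g_e-\sum_{j\ge j_0}c_j\Phi_{Q_{x,j}}
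\]
and of the analogous function $\check A^\infty_x$ of $\check W$, taken with the opposite sign. The series converges a.s., because $\EE|\Phi_{Q_{x,j}}|\le C\sqrt j$. Define $A_x$ by keeping only the edges $e\in E(x+B_D)$ and the indices $j$ with $Q_j\subset B_D$. Define $\check A_x$ likewise.

We use two bounds. By independence,
\begin{equation}\label{b1}
\EE\Big[e^{\sum_ea_eg_e}\Big]\le e^{C\|a\|_2^2}\qquad\text{if }\|a\|_\infty\le\tfrac12\min_i\alpha_i .
\end{equation}
Next, let $(a_{x,j})$ be real numbers vanishing for $j<j_1$, and put $z=\sum|a_{x,j}|\sqrt j$. H\"older's inequality with weights $|a_{x,j}|\sqrt j/z$, together with Lemma~\ref{key} for $s=\pm z/\sqrt j$, gives
\begin{equation}\label{b2}
\EE\Big[e^{\sum a_{x,j}\Phi_{Q_{x,j}}}\Big]\le e^{Cz^2}\qquad\text{if }z\le\tfrac14\sqrt{j_1}.
\end{equation}
Note that $\sum_{j\ge j_1}c_j\sqrt j\le Cj_1^{-1/6}$.

For (i), separate the two sums in $\langle\nu,A\rangle$ by the Cauchy--Schwarz inequality. For the second sum we have $z\le Cpj_0^{-1/6}$, and we choose $j_0$ so that \eqref{b2} applies. The coefficients of the first sum are given by a convolution of $\nu$ with a truncation of $\theta$. Their $\ell^2$ norm is at most $\|\nu\|_1\|\theta\|_2$, and their supremum is at most $\|\nu\|_2\|\theta\|_2$. So \eqref{b1} applies once $\varepsilon$ is small.

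For (ii), we may assume that $D$ is large. The edges omitted from $A_x$ carry coefficients of $\ell^2$ norm at most $CD^{-1/6}$, and the omitted indices satisfy $j\ge D/C$. By \eqref{b1} and \eqref{b2},
\[
\EE\big[\exp\big(\pm cD^{1/6}(A^\infty_x-A_x)\big)\big]\le C
\]
for some $c>0$. Both arguments apply equally to $\check A$, and Markov's inequality concludes.
\end{proof}

\subsection{The accelerated measure}

Fix $R\ge1$, and let $y+B_R\subset\Lambda$. Let $p_y=1/G_R(\tau_y\w)$ be the probability that the walk from $y$ leaves $y+B_R$ before returning to $y$. Loops in $\Lambda$ have the same weight for $\w$ as their reversals have for $\check\w$. So $p_y$ is also the corresponding probability for $\check\w$. Set
\[
Y_y=\pi(y)\,p_y .
\]
For every set $\Delta$ with $y\in\Delta\subset y+B_R$,
\begin{equation}\label{cut}
Y_y\le\sum_{\underline e\in\Delta,\ \overline e\notin\Delta}Z_e .
\end{equation}
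To see this, decompose according to the first edge $e$ by which the walk leaves $\Delta$. The part $\sigma$ of the path from $y$ to $\underline e$ does not return to $y$, and $\pi(y)\w_\sigma=\pi(\underline e)\check\w_{\check\sigma}$. The weights $\check\w_{\check\sigma}$ sum to at most one.

Taking $\Delta=y+B_k$ in \eqref{cut} gives $Y_y\le\sum_{|x-y|_\infty=k}\pi(x)$ for $1\le k\le R$. Let $\mathcal N_y$ be the finite set of measures $\nu=\frac1R\sum_{k=1}^R\delta_{x_k}$ with $|x_k-y|_\infty=k$. They satisfy $\|\nu\|_1=1$ and $\|\nu\|_2=R^{-1/2}$. With $\bar\beta_y=\max_{y+B_R}\beta$, the geometric mean of the $R$ bounds gives
\[
Y_y\le C_R\,\bar\beta_y\max_{\nu\in\mathcal N_y}e^{\langle\nu,\log\psi\rangle}.
\]
Consequently, if $|\log\psi-A-\check A|\le1$ on $y+B_R$, then for $q\ge1$
\begin{equation}\label{Yq}
Y_y^q\le C_{R,q}\Big(\bar\beta_y^{3q}+\sum_{\nu\in\mathcal N_y}e^{3q\langle\nu,A\rangle}+\sum_{\nu\in\mathcal N_y}e^{3q\langle\nu,\check A\rangle}\Big).
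\end{equation}

\subsection{Proof of Theorem~\ref{thB}}

The walk is transient by Theorem~\ref{known}(b), so $\rho$ is defined. Let $q>1$. Apply Proposition~\ref{local} with $p=3q$ and $D=\infty$, and take $R\ge(3q/\varepsilon)^2$. By \eqref{Yq}, $\|Y_0\|_q\le C$ for all boxes $\Lambda\supset B_R$. The same bound holds for $\rho_\Lambda/G_R=\EE[Y_0\mid\w]$. By \eqref{lim},
\[
\EE[F\rho/G_R]\le C\|F\|_{q/(q-1)}
\]
for every bounded $F\geq0$ supported on a set $\{G\le t\}$. Hence $\rho/G_R\in L^q$.

By \eqref{inv}, the finite measure $(\rho/G_R)\cdot\PP$ is invariant for the accelerated process, provided that this process does not explode. The field $G_R(\tau_x\w)$ is finitely dependent, so for large $t$ the sites where it exceeds $t$ form only finite clusters. The walk therefore makes infinitely many steps from sites with jump rate at most $t$, and there is no explosion. This proves (b).

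For $p<\kappa$, write $\rho=G_R\cdot(\rho/G_R)$ with $q$ large. Theorem~\ref{known}(a) and H\"older's inequality give $\EE[\rho^p]<\infty$. If $\kappa>1$, then $\rho$ is integrable, and Theorem~\ref{thA}(b) gives a non-zero velocity. If $\kappa\le1$, then $\EE[G]\ge\EE[G_R]=\infty$, so there is no invariant probability, and the velocity is zero by Theorem~\ref{known}(a).\qed

\section{Proof of condition \Tp}

\begin{proposition}\label{back}
Let $\xi\cdot d_\alpha>0$ and $a,K>0$. As $L\to\infty$, the $\sP_0$-probability that the walk enters $\{x:\xi\cdot x\le-aL\}$ before leaving $B_L$ is $O(L^{-K})$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thC} from Proposition~\ref{back}]
Choose $\delta>0$ so that all the vectors $l\pm\delta Oe_j$, $2\le j\le d$, have positive scalar product with $d_\alpha$. Take $\tilde L=3L/\delta$. An exit point $x$ with $x\cdot l<L$ satisfies $\xi\cdot x\le-L$, where $\xi$ is either $l$ or one of these vectors. The walk reaches $x$ before leaving $B_{CL}$. So this event has probability $O(L^{-K})$ for every $K$. Hence $(P)_M$ holds for every $M$, and Theorem~\ref{CR} applies.
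\end{proof}

We now prove Proposition~\ref{back}. Normalize $|\xi|_\infty=1$, and let $\mathbf e$ be a lattice unit vector with $\xi\cdot\mathbf e=1$. Take $\Lambda=B_{2L}$.

\subsection{Layers}

For an integer $\ell\ge2$, put
\[
\cH_k=\{x:k\ell\le\xi\cdot x<k\ell+1\},\qquad\cH=\bigcup_{k\in\ZZ}\cH_k .
\]
A nearest-neighbour path cannot jump over a layer $\cH_k$. Each lattice line parallel to $\mathbf e$ meets $\cH$ once every $\ell$ sites.

Write $\check\sP^\w$ and $\check\sP$ for the quenched and annealed laws of the walk in $\check\w$. By Lemma~\ref{rev} and Theorem~\ref{known}(b), this walk satisfies $\xi\cdot X_n\to-\infty$ a.s. For $y\in\cH_k$, let $q_y^\pm$ be the $\check\sP_y^\w$-probability that the first visit to $\cH$ at a positive time occurs in $\cH_{k\pm1}$. If $\ell>dR+1$ and $y+B_R\subset\Lambda$, then $q_y^\pm\le p_y$, that is,
\begin{equation}\label{qY}
\pi(y)q_y^\pm\le Y_y .
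\end{equation}

\subsection{A typical event}

Tile $\ZZ^d$ by cubes of side $r=\lceil L^\eta\rceil$. For a tile $B$, let $B^+$ be the concentric cube of side $3r$, and put $m_B=|\cH\cap B|$. We consider only the tiles which meet $B_L$.

\begin{lemma}\label{good}
Given $K$, there are constants $\eta\in(0,\frac1{8d}]$, $n_1$, $R\ge n_1$, $\ell>dR+1$, $c>0$ and $C_1$ such that the following hold with probability $1-O(L^{-K})$.
\begin{enumerate}
\item[(E1)] $|\log Z_e|\le L^{1/4}$ for all $e\in E(\Lambda)$.
\item[(E2)] For every tile $B$, all but at most $n_1$ vertices of $B^+$ lie in a single connected component of the graph formed by the edges $e\in E(B^+)$ with $\min(Z_e,Z_{\check e})\ge L^{-1/4}$.
\item[(E3)] For every tile $B$, with sums over $y\in\cH\cap B$,
\[
\sum Y_y^2\le C_1m_B,\qquad\sum\pi(y)q_y^-\ge c\,m_B,\qquad\sum\pi(y)q_y^+\le\frac c{16}\,m_B .
\]
\end{enumerate}
\end{lemma}

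\begin{proof}
\emph{Property (E1).} Proposition~\ref{local} with $D=\infty$ and H\"older's inequality give $\EE[Z_e^{\pm s}]\le C$ for some $s>0$. Markov's inequality and a union bound conclude.

\emph{Property (E2).} Put $p=4(K+d+1)$. For $n$ distinct edges $f_1,\dots,f_n$, the measure $\nu=\frac pn\sum_i\delta_{\underline{f_i}}$ has $\|\nu\|_1=p$ and $\|\nu\|_2\le p\sqrt{2d/n}$. Apply H\"older's inequality with three factors, and Proposition~\ref{local} with parameters $3p$ and $D=\infty$. For a suitably large $n$, which we now fix, this gives
\[
\EE\Big[\prod_{i=1}^nZ_{f_i}^{-p/n}\Big]\le C .
\]
So the probability that $Z_{f_i}<L^{-1/4}$ for all $i$ is at most $CL^{-p/4}$. Choose $\eta=\min\big(\frac1{8d},\frac1{dn}\big)$. There are $O(L^dr^{dn})=O(L^{d+1})$ choices of a tile and of $n$ edges in $E(B^+)$. Hence, with probability $1-O(L^{-K})$, each $B^+$ contains fewer than $n$ edges with $Z_e<L^{-1/4}$.

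Removing these edges and their reversals leaves at most $n$ components. By the edge isoperimetric inequality in a cube, a component containing at most half of the vertices has at most $Cn^2$ of them. So (E2) holds for large $L$, with $n_1=Cn^3$.

\emph{A concentration bound.} Fix an integer $k\ge(K+d)/\eta$. Let $(f_y)_{y\in\cH\cap B}$ be variables bounded in $L^{2k}$, where $f_y$ depends only on the values of $W$ on $E(y+B_{2\sqrt r})$. Split $\cH\cap B$ into $O(r^{d/2})$ residue classes, within each of which the $f_y$ are independent. The Marcinkiewicz--Zygmund inequality gives
\[
\Big\|\sum(f_y-\EE[f_y])\Big\|_{2k}\le C(r^{d/2}m_B)^{1/2}.
\]
Since $m_B\ge r^d/(2\ell)$ for large $L$, and $d\ge2$, for each fixed $t>0$ we get
\begin{equation}\label{conc}
\PP\Big(\Big|\sum(f_y-\EE[f_y])\Big|>t\,m_B\Big)=O(r^{-k})=O(L^{-K-d}).
\end{equation}
This permits a union bound over the tiles. The same holds with $\check W$ in place of $W$.

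\emph{First bound in (E3).} Apply Proposition~\ref{local} with $p=12k$ and $D=\sqrt r$, and fix $R\ge\max(n_1,(12k/\varepsilon)^2)$. By (ii), we may assume that $|\log\psi-A-\check A|\le1$ throughout $\Lambda$. By (i), each of the three terms in \eqref{Yq} with $q=2$ satisfies the hypotheses of \eqref{conc}. This gives the first bound, with $C_1$ independent of $\ell$.

\emph{Local bounds on $q^\pm$.} Let $R'>R$ be a constant, to be chosen after $\ell$. For $y\in\cH_i$, consider the walk in $\check\w$ started at $y$ and stopped at its next visit to $\cH$. Let $\underline q_y$ be the probability that it stops in $\cH_{i-1}$ without having left $y+B_{R'}$. Let $\bar q_y$ be the probability that it stops in $\cH_{i+1}$ or leaves $y+B_{R'}$. These are local functions of $\check W$, and
\[
\underline q_y\le q_y^-,\qquad q_y^+\le\bar q_y\le p_y .
\]
Put
\begin{align*}
c_0&=\check\sP_0\big(X_1=-\mathbf e,\ \xi\cdot X_n\le-1\text{ for all }n\ge1\big),\\
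\delta(\ell,R')&=\check\sP_0\big(X\text{ leaves }B_{R'}\text{ no later than it enters }\{\xi\cdot x\le-\ell-1\}\big).
\end{align*}
Since $\xi\cdot X_n$ a.s.\ attains its maximum, the Markov property and translation invariance give $\check\sP_0(\sup_n\xi\cdot X_n\le0)>0$. The environment at $0$ is independent of the environment in $\{\xi\cdot x\le-1\}$, so $c_0>0$. Also $\delta(\ell,R')\to0$ as $R'\to\infty$. Uniformly in $y\in\cH$,
\begin{equation}\label{qmean}
\EE[\underline q_y]\ge c_0-\delta(\ell,R'),\qquad
\EE[\bar q_y]\le\check\sP_0\big(\sup_n\xi\cdot X_n>\ell-1\big)+\delta(\ell,R').
\end{equation}
We require $\delta(\ell,R')\le c_0/2$.

\emph{Second bound in (E3).} Since $\check\beta$ is independent of $\check\w$, there is $c_1>0$, independent of $\ell$ and $R'$, with $\PP(\check\beta_y\underline q_y\ge c_1)\ge3c_1$. By Proposition~\ref{local}(i) there is $t$, also independent of $\ell$ and $R'$, such that $\PP(A_y<-t)$ and $\PP(\check A_y<-t)$ are at most $c_1/4$. Apply \eqref{conc} to the indicators of these three events. We find that at least $c_1m_B$ sites of $\cH\cap B$ satisfy
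\[
\pi(y)q_y^-\ge\psi(y)\check\beta_y\underline q_y\ge c_1e^{-2t-1}.
\]
This is the second bound, with $c=c_1^2e^{-2t-1}$.

\emph{Third bound in (E3).} The ratio $\zeta_y=\bar q_y/p_y$ is a local function of $\check W$ with values in $[0,1]$. For every $s>0$,
\[
\EE[\zeta_y^2]\le\PP(p_0<s)+\EE[\bar q_y]/s .
\]
Choose $s$ small, then $\ell$ large, then $R'$ large. By \eqref{qmean} we can ensure that $\EE[\zeta_y^2]\le c^2/(512\,C_1)$. By \eqref{conc} we may then assume $\sum\zeta_y^2\le c^2m_B/(256\,C_1)$. The Cauchy--Schwarz inequality gives
\[
\sum\pi(y)q_y^+\le\sum Y_y\zeta_y\le c\,m_B/16.\qedhere
\]
\end{proof}

\subsection{A weighted energy estimate}

Assume (E1)--(E3), with $L$ large. The rest of the argument is deterministic. Set
\[
F=\{x:\xi\cdot x\le-aL\},\qquad U=B_L\setminus F .
\]
For $x\in U$, let $u(x)$ be the $\sP_x^\w$-probability that the exit point from $U$ lies in $F$. Put $u=0$ outside $U$. It suffices to show that $u(0)\le e^{-c'L^{1/3}}$ for some $c'>0$.

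Let $\lambda=L^{-2/3}$. Define $\Theta=e^{\lambda k}$ on $\cH_k$, and extend $\Theta$ outside $\cH$ as the $\check\sP^\w_x$-expectation of its value at the first visit to $\cH$. Then
\begin{equation}\label{Theta}
|\log\Theta(x)-\lambda\,\xi\cdot x/\ell|\le\lambda .
\end{equation}
The quantity $\sum_x\check\w(y,x)\Theta(x)-\Theta(y)$ vanishes for $y\notin\cH$. For $y\in\cH$ it equals
\[
\Theta(y)\big((e^\lambda-1)q_y^+-(1-e^{-\lambda})q_y^-\big)\le-(1-e^{-\lambda})\Theta(y)(q_y^--2q_y^+).
\]

Consider the energy
\[
\cE=\sum_{x,y}\Theta(x)Z_{xy}(u(y)-u(x))^2 .
\]
Write $(u(y)-u(x))^2=u(y)^2-u(x)^2-2u(x)(u(y)-u(x))$. For $x\in U$ we have
\[
\sum_yZ_{xy}(u(y)-u(x))=-\sum_{y\in F}Z_{xy},
\]
and for $y\in U$ we have $Z_{xy}=\pi(y)\check\w(y,x)$. Since $0\le u\le1$, we obtain
\begin{equation}\label{energy}
\cE+(1-e^{-\lambda})\sum_{y\in\cH}\Theta(y)\pi(y)(q_y^--2q_y^+)u(y)^2\le2\sum_{x\in U,\ y\in F}\Theta(x)Z_{xy}.
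\end{equation}

We bound the sum on the left from below, one tile at a time. Fix a tile $B$ and a vertex $z$ of the large component in (E2). Put
\[
\cE_B=\sum_{(x,y)\in E(B^+)}Z_{xy}(u(y)-u(x))^2 .
\]
Let $y\in\cH\cap B$, and let $C_R'=2d|B_R|+1$. Consider the set of vertices that can be reached from $y$ along directed edges with $Z_e\ge Y_y/C_R'$. By \eqref{cut}, this set is not contained in $y+B_R$. So there is a self-avoiding path of such edges from $y$ to the outside of $y+B_R$. It has more than $R\ge n_1$ vertices, so it meets the large component.

Thus $y$ is joined to $z$ in $B^+$ by a self-avoiding path on which $Z_e\ge\min(Y_y/C_R',L^{-1/4})$. By the Cauchy--Schwarz inequality,
\[
(u(y)-u(z))^2\le Cr^d\big(L^{1/4}+1/Y_y\big)\cE_B .
\]
Multiply by $Y_y$ and sum. Using \eqref{qY}, the first bound in (E3), and $\eta\le1/(8d)$, we get
\[
\sum_{y\in\cH\cap B}\pi(y)q_y^\pm(u(y)-u(z))^2\le Cr^{2d}L^{1/4}\cE_B\le CL^{1/2}\cE_B .
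\]
The other two bounds in (E3) now give
\begin{align*}
\sum_{y\in\cH\cap B}\pi(y)q_y^-u(y)^2&\ge\frac c2\,m_B\,u(z)^2-CL^{1/2}\cE_B,\\
\sum_{y\in\cH\cap B}\pi(y)q_y^+u(y)^2&\le\frac c8\,m_B\,u(z)^2+CL^{1/2}\cE_B .
\end{align*}
By \eqref{Theta}, $\Theta$ varies by a factor of at most $2$ on $B^+$. The terms in $u(z)^2$ therefore cancel, and
\[
\sum_{y\in\cH\cap B}\Theta(y)\pi(y)(q_y^--2q_y^+)u(y)^2\ge-CL^{1/2}\,\cE_B\min_{B^+}\Theta .
\]
The cubes $B^+$ have bounded overlap. Summing over the tiles, the sum on the left of \eqref{energy} is at least $-CL^{1/2}\cE$. Since $\lambda L^{1/2}\to0$, we deduce from \eqref{energy}, \eqref{Theta} and (E1) that
\[
\cE\le CL^d\exp\big(L^{1/4}-aL^{1/3}/\ell\big).
\]

Finally, follow the path $0,\mathbf e,\dots,(L+1)\mathbf e$. Along it $\Theta\ge1/2$ and $Z_e\ge e^{-L^{1/4}}$, and $u$ vanishes at its last vertex. Hence
\[
u(0)^2\le2(L+1)e^{L^{1/4}}\cE\le CL^{d+1}\exp\big(2L^{1/4}-aL^{1/3}/\ell\big).
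\]
Together with Lemma~\ref{good}, this gives $\EE[u(0)]=O(L^{-K})$. Proposition~\ref{back}, and with it Theorem~\ref{thC}, follows.\qed

\end{document}
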